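\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dd}{\,\mathrm d}

\begin{document}

\title[Simple or critical zeros in higher degree]
{More than a quarter of the zeros of a degree three $L$-function are simple or on the critical line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{11M26, 11F66}

\begin{abstract}
For a fixed cuspidal automorphic $L$-function over $\mathbb Q$, we show without any hypothesis that more than $71\%$ of the zeros in degree two, and more than $28\%$ in degree three, are simple or on the critical line. In every degree $d\ge2$, a positive proportion of the zeros are on the line or have multiplicity at most $d/2$. In a polynomial model of the information we use, neither can $d/2$ be lowered nor can $28\%$ be raised above $1/3$.
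\end{abstract}

\maketitle

\section{Introduction}

Let $\pi$ be a unitary cuspidal automorphic representation of $\GL_d(\mathbb A_{\mathbb Q})$. All nontrivial zeros $\rho=\beta+i\gamma$ of $L(s,\pi)$ are expected to lie on the critical line, and almost all are expected to be simple. We denote by $N(T)$ their number in $0<\gamma\le T$, each counted according to its multiplicity $m_\rho$. For an integer $k\ge2$ we put
\[
 B_k(T)=\sum_{\substack{\rho\ \mathrm{distinct},\ 0<\gamma\le T\\ \beta\ne1/2,\ m_\rho\ge k}}m_\rho .
\]
Then $N_{s\cup0}(T)=N(T)-B_2(T)$ is the number of zeros that are simple or critical.

For $\zeta(s)$, Montgomery~\cite{Mon} deduced from the Riemann hypothesis that two thirds of the zeros are simple. An argument found by Claude and verified by Alp\"oge and Furman~\cite{AF} removed the hypothesis and placed these zeros on the line. Lamzouri~\cite{Lam} gave a second proof and obtained the lower proportion $0.88762$ for $N_{s\cup0}$. Cobeli and Zaharescu~\cite{CZ} passed $8/9$, and Knausg\aa rd~\cite{Kna} obtained $0.88931$. Wang~\cite{Wan} adapted the method to short intervals.

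Much less has been published for a fixed $L$-function of higher degree. In degree two, Hafner~\cite{Haf} proved that a positive proportion of the zeros of a modular $L$-function are critical. Booker~\cite{Boo2} proved that infinitely many are simple, and Pearce-Crump~\cite{PC} gives the count $\Omega(T^{4/35-\varepsilon})$. In degree three, Booker~\cite{Boo1} found infinitely many zeros of odd order. Conrey, Kwan, Lin and Turnage-Butterbaugh~\cite{CKLT} obtain a positive proportion of critical zeros in that degree, but on average over Dirichlet twists. Our results concern a single $L$-function and assume neither the Riemann hypothesis nor the Ramanujan conjecture.

\begin{theorem}\label{T1}
For every $\pi$ as above,
\[
 \liminf_{T\to\infty}\frac{N_{s\cup0}(T)}{N(T)}\ge
 \begin{cases}
 1-\dfrac1{2\sqrt3}=0.7113\ldots&\text{if } d=2,\\[3mm]
 \dfrac23-\dfrac2{3\sqrt3}=0.2817\ldots&\text{if } d=3.
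 \end{cases}
\]
\end{theorem}

By~\cite{GJ}, the second bound applies to the symmetric square of Ramanujan's $\Delta$, and to that of any elliptic curve over $\mathbb Q$ without complex multiplication. Theorem~\ref{T1} is the case $k=2$ of the following statement.

\begin{theorem}\label{T2}
For all $d\ge2$ and $k\ge2$,
\begin{equation}\label{main}
 \limsup_{T\to\infty}\frac{B_k(T)}{N(T)}
 \le\frac{k}{k-1}\cdot\frac{d-2+\sqrt{(d-2)^2+1/3}}{2d}.
\end{equation}
The right side is less than $1$ whenever $k>d/2$. Hence a positive proportion of the zeros lie on the critical line or have multiplicity at most $d/2$.
\end{theorem}

These theorems fall short of what one would most like to know. They do not show that a positive proportion of the zeros in degree three are critical, or that a positive proportion are simple. They also do not improve any bound for $\zeta(s)$. In Section~\ref{limits} we show that, in a polynomial model, the information used here cannot give more than $1/3$ in degree three, and cannot give a bound below $1$ in~\eqref{main} when $k\le d/2$.

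\section{The argument for the zeta function in brief}

In~\cite{AF}, Weil's quadratic form is restricted to a finite-dimensional space of test functions. This gives a symmetric matrix $W$, which is a sum over the zeros. A critical zero contributes a positive matrix of rank one. A pair $\{\rho,1-\bar\rho\}$ off the line contributes a matrix with at most one positive eigenvalue, whatever its multiplicity. The connection between such pairs and the index of Weil's form goes back to Bombieri~\cite{Bom}. The trace of $W$ is essentially the number $M$ of zeros involved, and $\|W\|_{\HS}^2$ is computed from the primes.

A multiple pair off the line uses at least four zeros but supplies only one positive direction. If $B$ zeros belong to such pairs, this leads to
\begin{equation}\label{old}
 B\le\frac{\|W\|_{\HS}^2-M}{3/2+\sqrt2}+o(M);
\end{equation}
see~\cite{Lam} and~\cite[Sections~3--4]{CZ}. We take the construction of $W$ from~\cite{AF} and the counting of blocks from~\cite{CZ}.

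\section{The passage to higher degree}\label{plan}

In degree $d$ the zeros are $d$ times denser, while the usable primes still end at $T$. So $W$ has only about $M/d$ rows, and its eigenvalues have mean $d$. The proof has three parts.

\smallskip
\noindent\texttt{(A)} We truncate the eigenvalues at $2$. Suppose that $W$ has $D$ rows and is built from $M$ zeros, of which $B$ are off the line and have multiplicity at least $k$. In Sections~\ref{linear} and~\ref{zeros} we show that
\begin{equation}\label{A}
 M-\Big(1-\frac1k\Big)B\ge D+\frac12\tr W-\frac12\sqrt D\,\|W-2I\|_{\HS}.
\end{equation}

\noindent\texttt{(B)} In Sections~\ref{zeros} and~\ref{primes} we show that, given $\varepsilon>0$, the test functions can be chosen so that for all large $T$
\begin{equation}\label{B}
 |M-dD|\le\varepsilon D,\qquad |\tr W-dD|\le\varepsilon D,\qquad
 \|W-dI\|_{\HS}^2\le\Big(\frac13+\varepsilon\Big)D.
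\end{equation}
The last estimate corresponds to the pair correlation computed by Rudnick and Sarnak~\cite{RS}. We need only an upper bound, and so we do not need their hypothesis on prime powers.

\smallskip
\noindent\texttt{(C)} We insert~\eqref{B} in~\eqref{A} and sum over dyadic intervals.

\smallskip
Inserting~\eqref{B} in the known inequality~\eqref{old} would already give the proportions $0.599$ and $0.275$ in Theorem~\ref{T1}. Inequality~\eqref{A} does better because it also uses the size of the matrix.

\section{A truncated trace inequality}\label{linear}

\begin{lemma}\label{Llinear}
Let $W=P+Q$ be a sum of real symmetric $D\times D$ matrices. Suppose that $P\succeq0$, that $\tr P\le n$, and that $Q$ is negative semidefinite on a subspace of codimension at most $b$. Then
\[
 n+2b\ge D+\frac12\tr W-\frac12\sqrt D\,\|W-2I\|_{\HS}.
\]
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto that subspace. We have $\tr\Pi\ge D-b$, $\tr(\Pi P)\le n$ and $\tr(\Pi Q)\le0$. Therefore
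\[
 \tr\big(\Pi(2I-W)\big)\ge2(D-b)-n.
\]
Let $x_1,\dots,x_D$ be the eigenvalues of $2I-W$. In an orthonormal eigenbasis the diagonal entries of $\Pi$ lie in $[0,1]$. Hence, by Cauchy's inequality,
\[
 \tr\big(\Pi(2I-W)\big)\le\sum_j\frac{x_j+|x_j|}2
 \le D-\frac12\tr W+\frac12\sqrt D\,\|W-2I\|_{\HS}.
\]
The lemma follows on comparing the two bounds.
\end{proof}

\section{An explicit matrix and its decomposition}\label{zeros}

\subsection{Standard facts}
From now on $d\ge2$, and implied constants may depend on $\pi$ and on the fixed test functions. We write
\[
 -\frac{L'}{L}(s,\pi)=\sum_{n\ge1}\frac{\Lambda(n)a(n)}{n^s},\qquad
 \xi(s)=q^{s/2}L_\infty(s)L(s,\pi),\qquad
 L_\infty(s)=\prod_{j=1}^d\Gamma_{\RR}(s+\mu_j).
\]
The following facts can be found in~\cite[Section~2]{RS} and~\cite[Chapter~5]{IK}. The function $\xi$ is entire, and $\xi(s)$ is a constant multiple of $\overline{\xi(1-\bar s)}$. Its zeros are the nontrivial zeros, and they lie in $0\le\beta\le1$. There are $O(\log(|t|+2))$ of them with $|\gamma-t|\le1$, and
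\begin{equation}\label{count}
 N(T)=\frac d{2\pi}T\log T+O(T).
\end{equation}
By~\cite{LRS,MS}, there is a $\theta<1/2$ such that $|a(p^r)|\le dp^{r\theta}$ for all prime powers and $\operatorname{Re}\mu_j\ge-\theta$ for all $j$.

We put $z_\rho=-i(\rho-1/2)$. Then $|\operatorname{Im}z_\rho|\le1/2$, the critical zeros are those with $z_\rho$ real, and the multiset of all $z_\rho$ is invariant under conjugation.

\subsection{The matrix}
Fix $0<\lambda<1$ and an even function $\varphi\in C_c^\infty((-1/2,1/2))$ with $0\le\varphi\le1$. Set
\[
 \sigma=\int\varphi^2\le1,\qquad h(z)=\int\varphi(u)e^{iuz}\dd u,\qquad
 K(z)=\int\varphi(u)^2e^{iuz}\dd u.
\]
Then $h(\bar z)=\overline{h(z)}$, and integration by parts gives
\begin{equation}\label{decay}
 h(x+iy)\ll_A e^{|y|/2}(1+|x|)^{-A}
\end{equation}
for every $A>0$. Parseval's identity on $[-1/2,1/2]$, applied to $\varphi(u)e^{iuz}$ and $\varphi(u)e^{-iuz'}$, gives
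\begin{equation}\label{parseval}
 \sum_{j\in\ZZ}h(z-2\pi j)h(z'-2\pi j)=K(z-z')\qquad(z,z'\in\CC).
\end{equation}

Let $\ell=\lambda\log T$, let $J=\{j\in\ZZ:T\le2\pi j/\ell\le2T\}$, and let $D=|J|$. Let $\mathcal Z$ be the set of distinct zeros with $T-\sqrt T<\gamma\le2T+\sqrt T$, and let $M$ be the sum of their multiplicities. By~\eqref{count},
\begin{equation}\label{MD}
 D=\frac{T\ell}{2\pi}+O(1),\qquad M=\Big(\frac d\lambda+o(1)\Big)D.
\end{equation}
We define a column vector and a matrix by
\[
 v(z)=\big(h(\ell z-2\pi j)\big)_{j\in J},\qquad
 W=\sum_{\rho\in\mathcal Z}m_\rho\,v(z_\rho)v(z_\rho)^{\mathsf t}.
\]
The matrix $W$ is symmetric, and it is real because $v(\bar z)=\overline{v(z)}$.

\subsection{Counting the blocks}
Let $P$ be the contribution to $W$ of the $n$ simple critical zeros in $\mathcal Z$, and let $Q=W-P$. For real $z$, identity~\eqref{parseval} gives $\|v(z)\|^2\le\sigma\le1$. Thus $P\succeq0$ and $\tr P\le n$.

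We divide the other zeros into blocks, a block being either one multiple critical zero or one pair $\{\rho,1-\bar\rho\}$ off the line. Let $b$ be the number of blocks. Write $v(z_\rho)=x+iy$ with real vectors $x,y$. A block of the first kind contributes $m_\rho xx^{\mathsf t}$ to $Q$, and a block of the second kind contributes $2m_\rho(xx^{\mathsf t}-yy^{\mathsf t})$. So $Q$ is negative semidefinite on the orthogonal complement of the $b$ vectors $x$.

Let $B$ be the total multiplicity of the zeros in $\mathcal Z$ with $\beta\ne1/2$ and $m_\rho\ge k$. These zeros form at most $B/(2k)$ blocks. Every other block has total multiplicity at least two. Hence
\[
 n+2b\le M-B+\frac Bk,
\]
and Lemma~\ref{Llinear} proves~\eqref{A}.

\subsection{The trace}
If $T+\sqrt T<\gamma\le2T-\sqrt T$, then~\eqref{decay} and~\eqref{parseval} give
$v(z_\rho)^{\mathsf t}v(z_\rho)=\sigma+O(T^{-10})$. The remaining zeros of $\mathcal Z$ have total multiplicity $O(\sqrt T\log T)$. For each of them $\|v(z_\rho)\|^2\ll T^{\lambda/2}$, by~\eqref{decay}. Since $\lambda<1$, we obtain
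\begin{equation}\label{trace}
 \tr W=\Big(\frac{\sigma d}{\lambda}+o(1)\Big)D.
\end{equation}

\section{The prime sums and the end of the proof}\label{primes}

Put $c_n=\Lambda(n)a(n)/\sqrt n$ and $X=e^\ell=T^\lambda$.

\begin{lemma}\label{Lprimes}
We have $\sum_{n\le X}|c_n|^2\ll\ell^2$ and
\[
 \sum_{n\le X}|c_n|^2\Big(1-\frac{\log n}\ell\Big)\le\Big(\frac16+o(1)\Big)\ell^2.
\]
\end{lemma}

\begin{proof}
Remove the Euler factors at the primes dividing $q$ from the Rankin--Selberg function $L(s,\pi\times\tilde\pi)$. The remaining product converges absolutely for $\operatorname{Re}s>1$ and has a simple pole at $s=1$; see~\cite{JS} and~\cite[Section~2]{RS}. The negative of its logarithmic derivative is $\sum_{(n,q)=1}\Lambda(n)|a(n)|^2n^{-s}$. The omitted prime powers give a convergent sum at $s=1$, because $\theta<1/2$. Therefore
\[
 \sum_n\frac{\Lambda(n)|a(n)|^2}{n^{1+\delta}}\sim\frac1\delta\qquad(\delta\to0^+).
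\]
The terms are nonnegative, so Karamata's Tauberian theorem gives
\[
 S(x):=\sum_{n\le x}\frac{\Lambda(n)|a(n)|^2}{n}\sim\log x.
\]
Since $\Lambda(n)\le\log n$, the first sum in the lemma is at most $\ell S(X)$. The second is at most
\[
 \ell\int_0^1u(1-u)\dd S(e^{\ell u})=\ell\int_0^1(2u-1)S(e^{\ell u})\dd u\sim\frac{\ell^2}6.\qedhere
\]
\end{proof}

We use the explicit formula in the following form~\cite[Proposition~2.1]{RS}. If $H(z)=\int g(u)e^{iuz}\dd u$ with $g\in C_c^\infty((-\ell,\ell))$, then
\begin{equation}\label{explicit}
 \sum_{\rho\ \mathrm{distinct}}m_\rho H(z_\rho)=\frac1{2\pi}\int_\RR H(t)\big(\Omega(t)+V(t)\big)\dd t,
\end{equation}
where
\[
 \Omega(t)=\log q+2\operatorname{Re}\frac{L_\infty'}{L_\infty}\Big(\frac12+it\Big),\qquad
 V(t)=-2\operatorname{Re}\sum_{n\le X}c_nn^{-it}.
\]
This formula makes no assumption on the position of the zeros.

\begin{lemma}\label{Lvariance}
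Let $w\in C_c^\infty((0,\infty))$ be real and equal to $1$ on a neighbourhood of $[1,2]$. Then
\[
 \Big\|W-\frac d\lambda I\Big\|_{\HS}\le
 \bigg(\Big(\frac13\int w^2\Big)^{1/2}+\frac d\lambda\sqrt{1-\sigma}+o(1)\bigg)\sqrt D.
\]
\end{lemma}

\begin{proof}
For a real function $f$, write
\[
 \mathcal M(f)=\frac1{2\pi}\int_\RR f(t)v(t)v(t)^{\mathsf t}\dd t,
\]
and put $p(t)=w(t/T)V(t)$. We apply~\eqref{explicit} to $H(z)=h(\ell z-2\pi j)h(\ell z-2\pi j')$ for $j,j'\in J$. By~\eqref{decay}, the zeros outside $\mathcal Z$ contribute $O(T^{-10})$. Lemma~\ref{Lprimes} gives $V(t)\ll T$, so replacing $V$ by $p$ also costs $O(T^{-10})$. Thus
\begin{equation}\label{split}
 \|W-\mathcal M(\Omega)-\mathcal M(p)\|_{\HS}=o(1).
\end{equation}

We begin with $\mathcal M(\Omega)$. By Plancherel's theorem, $\Phi=\ell\mathcal M(1)$ has entries $\int\varphi(u)^2e^{2\pi i(j-j')u}\dd u$. Hence $0\preceq\Phi\preceq I$. Bessel's inequality, applied to each row, gives
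\[
 \|\Phi-I\|_{\HS}^2\le D\int_{-1/2}^{1/2}(1-\varphi^2)^2\le(1-\sigma)D.
\]
By Stirling's formula, $\Omega(t)=d\log T+O(1)$ on $[T/2,3T]$, and $\Omega(t)\ll\log(|t|+2)$ everywhere. In $\mathcal M(\Omega-d\log T)$, the part from $[T/2,3T]$ therefore has operator norm $O(1/\ell)$. The rest is negligible by~\eqref{decay}. Since $\mathcal M(d\log T)=(d/\lambda)\Phi$, it follows that
\begin{equation}\label{gamma}
 \Big\|\mathcal M(\Omega)-\frac d\lambda I\Big\|_{\HS}\le\Big(\frac d\lambda\sqrt{1-\sigma}+o(1)\Big)\sqrt D.
\end{equation}

Next we bound $\mathcal M(p)$. Its Hilbert--Schmidt norm can only increase if both indices run over all of $\ZZ$. So~\eqref{parseval} gives
\[
 \|\mathcal M(p)\|_{\HS}^2\le\frac1{4\pi^2}\iint p(t)p(t')K(\ell(t-t'))^2\dd t\dd t'.
\]
Here $K(x)^2=\int r(u)e^{iux}\dd u$, where $r=\varphi^2*\varphi^2$ satisfies $0\le r(u)\le(1-|u|)_+$. With the notation $\widehat f(y)=\int f(t)e^{iyt}\dd t$, we get
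\begin{equation}\label{fejer}
 \|\mathcal M(p)\|_{\HS}^2\le\frac1{4\pi^2\ell}\int\Big(1-\frac{|y|}\ell\Big)_+|\widehat p(y)|^2\dd y,
\end{equation}
and
\[
 \widehat p(y)=-T\sum_{2\le n\le X}\Big(c_n\widehat w\big(T(y-\log n)\big)+\overline{c_n}\,\widehat w\big(T(y+\log n)\big)\Big).
\]
The points $\pm\log n$ are at least $1/X$ apart, $T/X=T^{1-\lambda}$, and $\widehat w$ decays faster than any power. So the cross terms contribute $o(1)$ to the integral in~\eqref{fejer}. Each of the two diagonal terms belonging to $n$ contributes
\[
 |c_n|^2\bigg(2\pi T\Big(1-\frac{\log n}\ell\Big)\int w^2+O\Big(\frac1\ell\Big)\bigg).
\]
Lemma~\ref{Lprimes} now yields
\[
 \|\mathcal M(p)\|_{\HS}^2\le\frac{T\ell}{2\pi}\Big(\frac13\int w^2+o(1)\Big).
\]
Together with~\eqref{MD}, \eqref{split} and~\eqref{gamma}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T1} and~\ref{T2}]
Given $\varepsilon>0$, we fix $\lambda$, $\varphi$ and $w$ so that $\lambda$, $\sigma$ and $\int w^2$ are close enough to $1$. Then~\eqref{MD}, \eqref{trace} and Lemma~\ref{Lvariance} give~\eqref{B} for large $T$. Hence
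\begin{align*}
 \|W-2I\|_{\HS}^2&=\|W-dI\|_{\HS}^2+2(d-2)(\tr W-dD)+(d-2)^2D\\
 &\le\Big((d-2)^2+\frac13+O(\varepsilon)\Big)D.
\end{align*}
Substituting in~\eqref{A}, we find that
\[
 \Big(1-\frac1k\Big)B\le\bigg(\frac{d-2+\sqrt{(d-2)^2+1/3}}{2d}+O(\varepsilon)\bigg)M.
\]
Here $B\ge B_k(2T)-B_k(T)$ and $M\sim N(2T)-N(T)$. We sum over dyadic intervals and then let $\varepsilon\to0$. This proves~\eqref{main}. Taking $k=2$ and $d=2,3$ gives Theorem~\ref{T1}.

It remains to check that the right side of~\eqref{main} is less than $1$ when $k>d/2$. For $d=2$ it is at most $1/(2\sqrt3)$. For $d\ge3$ we have $k\ge(d+1)/2$ and $24(d-2)>d+1$, so
\begin{align*}
 \frac{d-2+\sqrt{(d-2)^2+1/3}}{2d}&\le\frac{d-2}d+\frac1{12d(d-2)}\\
 &<\frac{d-2}d+\frac2{d(d+1)}=\frac{d-1}{d+1}\le1-\frac1k.\qedhere
\end{align*}
\end{proof}

\section{The limits of the method}\label{limits}

Our proof uses the symmetry of the zeros, their density, and the explicit formula for primes below $T$. These data have a familiar finite model. The $N\approx d\log T$ zeros in an interval of length $2\pi$ become the zeros of a polynomial $Z$ of degree $N$ with $Z(0)=1$. The critical line becomes the unit circle. The functional equation says that $Z$ is \emph{self-inversive}, that is, its zeros are invariant under $z\mapsto1/\bar z$. The primes below $T$ correspond to the coefficients of $\log Z$ of index less than $N/d$, or equivalently to those of $Z$.

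The next proposition shows what these coefficients cannot force, whatever their values are. It is a statement about the model only.

\begin{proposition}
Let $m\ge1$ and $k\ge2$, and let $f$ be a complex power series with $f(0)=1$.
\begin{enumerate}
\item[(i)] There is a self-inversive $Z$ of degree $2km$ with $Z\equiv f\pmod{z^m}$, all of whose zeros are off the unit circle and have multiplicity at least $k$.
\item[(ii)] There is a self-inversive $Z$ of degree $6m$ with $Z\equiv f\pmod{z^{2m}}$, which has no zero on the unit circle, and at least two thirds of whose zeros are multiple.
\end{enumerate}
\end{proposition}

\begin{proof}
For a polynomial $P$ of degree less than $m$ with $P(0)=1$, and a complex number $c\ne0$, put
\[
 P^\sharp(z)=z^m\overline{P(1/\bar z)},\qquad
 G_{P,c}=P+z^m\Big(c+\frac c{\bar c}P^\sharp\Big).
\]
Then $G_{P,c}$ has degree $2m$, and $z^{2m}\overline{G_{P,c}(1/\bar z)}=(\bar c/c)G_{P,c}(z)$. So it is self-inversive. It has no zero on the unit circle if $|c|>2\max_{|z|=1}|P(z)|$.

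For (i), take $P\equiv f^{1/k}\pmod{z^m}$ and $Z=G_{P,c}^k$ with $|c|$ large.

For (ii), let $E$ be a polynomial of degree less than $m$ with $E(0)=0$. Let $\delta\in\CC$, and let $t\ne0$ be real and small. We take
\[
 R=P+tE,\qquad Z=G_{P,1/t}^2\,G_{R,\delta-2/t}.
\]
Modulo $z^{2m}$ the terms in $1/t$ cancel, and
\[
 Z\equiv P^2R+z^m\Big(2PE+\delta P^2+2PRP^\sharp+\frac{2-t\delta}{2-t\bar\delta}P^2R^\sharp\Big).
\]
The coefficients of $z,\dots,z^{2m-1}$ on the right define a map from the triples $(P,E,\delta)\in\CC^{2m-1}$ to $\CC^{2m-1}$. It is smooth in the real sense, jointly with $t$, near $t=0$. At $t=0$ it is
\[
 P^3+z^m\big(P(2E+\delta P)+3P^2P^\sharp\big).
\]
This last map has a smooth inverse. Indeed, the coefficients below $z^m$ determine $P$ as a cube root. The others then determine $2E+\delta P$, whose constant term is $\delta$.

By the implicit function theorem, $Z\equiv f\pmod{z^{2m}}$ can be solved for every small $t$, with $P$, $E$ and $\delta$ bounded as $t\to0$. For small $t\ne0$ neither factor of $Z$ vanishes on the unit circle. The squared factor accounts for $4m$ of the $6m$ zeros.
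\end{proof}

Part (i) shows that the condition $k>d/2$ in Theorem~\ref{T2} is sharp in the model. In particular, the model has no analogue of Theorem~\ref{T1} in degree four or more. Part (ii) shows that in degree three the model allows no constant above $1/3$, and forces no zero onto the circle.

\end{document}
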